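\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CM}{\mathcal{C}^{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Coherence and factorization in quasianalytic classes]
{Counterexamples to Oka coherence and unique factorization in quasianalytic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Oka's coherence theorem fails for some quasianalytic
Denjoy--Carleman classes in every dimension $d\geq2$. The local rings
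of these classes are not factorial and have infinite Krull dimension.
In the plane, we determine exactly the classes for which this happens.
We also prove that a quasianalytic Denjoy--Carleman local ring in
$d\geq 2$ variables is integrally closed if and only if its weight
sequence has moderate growth. The counterexamples are built from an
odd power substitution and a $\bar\partial$-correction, and are
detected by evaluating truncated Taylor series at non-real points of a
cusp.
\end{abstract}

\maketitle

\section{Introduction}

The sheaf of analytic functions is coherent, and its stalks are
Noetherian, factorial and integrally closed. The classical proofs use
Weierstrass division, which is unavailable in non-analytic
quasianalytic Denjoy--Carleman classes (Childress~\cite{Ch}).
Bierstone and Milman \cite[Section~1]{BM2} pointed out that neither
Noetherianity nor the flatness reflected in Oka's theorem on the sheaf
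of relations was known for quasianalytic classes. They proved a
stratified substitute for Oka's theorem. Recently, Belotto da Silva and
Kiro~\cite{BK} constructed classes with non-Noetherian local rings, and
showed that certain other classes have regular local rings in the
plane. A non-Noetherian ring may well be coherent and factorial, so
non-Noetherianity does not decide the remaining properties.

Our aim is to show that coherence, factoriality and integral closedness
can all fail, and to find out when they do. The counterexamples are
given in Section~5. They rest on estimates for truncated series and for
weights (Section~2), and on a construction of functions which vanish on
a real cusp but are not divisible by its equation (Section~4).
Section~3 contains a positive theorem on integral closedness.

\vspace{1ex}

We first fix the setting. Throughout, $M=(M_n)_{n\geq0}$ is a sequence
with $M_0=1$ whose quotients $\mu_n:=M_n/M_{n-1}$ satisfy
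$$ 1\leq\mu_1\leq\mu_2\leq\dots,\qquad \mu_n\to\infty,\qquad
   \mu_n\leq D^n,\qquad \sum_{n\geq1}\frac1{n\mu_n}=\infty, $$
for some $D\geq1$. Let $\CM$ be the sheaf of real smooth functions on
$\R^d$ which locally admit bounds
$|\partial^\alpha f|\leq CR^{|\alpha|}\alpha!\,M_{|\alpha|}$, and let
$A_d$ be its stalk at $0$. The class is quasianalytic, strictly larger
than the analytic class, and closed under composition, differentiation
and division by a coordinate. The ring $A_d$ is a local domain, embedded
in $\R[[x_1,\dots,x_d]]$ by Taylor expansion (see \cite{BM1,T2}).

A ring is \emph{coherent} if the module of relations among any finitely
many elements is finitely generated. A sheaf of rings is coherent if the
sheaf of relations among any finitely many local sections is of finite
type. In that case its stalks are coherent rings.

For $t>0$ put
$$ h(t):=\min_{n\geq0}M_nt^n,\qquad
   w(t):=-\log h(t)=\sum_{n\geq1}\log^+\frac1{\mu_nt}. $$
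The function $w$ is continuous and non-increasing. Following \cite{BK},
we say that $M$ satisfies the \emph{scale-growth condition} $(G_\beta)$,
where $0\leq\beta<1$, if there are $R>1$ and $c>0$ such that
\begin{equation*}\tag{$G_\beta$}
   w(t/R)\geq\exp(ct^{-\beta})\,w(t)\quad\text{for all small }t>0 .
\end{equation*}
Condition $(G_0)$ is equivalent to \emph{moderate growth}, that is,
$M_{m+n}\leq C^{m+n}M_mM_n$ for some $C$ (see \cite{BK} and
\cite[Section~1.1]{T3}). We prove the following.

\begin{itemize}
\item If $(G_\beta)$ fails for some $\beta<1$ and $d\geq2$, then neither
$A_d$ nor the sheaf $\CM$ on $\R^d$ is coherent, $A_d$ is not factorial,
and $A_d$ has an uncountable chain of prime ideals
(Theorem~\ref{main}).
\item For $d\geq2$, the ring $A_d$ is integrally closed if and only if
$M$ has moderate growth (Theorems~\ref{normal} and~\ref{criterion}).
\item In the plane, each of coherence, factoriality and finite Krull
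dimension is equivalent to the validity of all the conditions
$(G_\beta)$ (Corollary~\ref{plane}).
\end{itemize}

The counterexamples to Noetherianity in \cite{BK} concern specially
constructed weights, whereas Theorem~\ref{main} applies to every weight
violating one of the conditions $(G_\beta)$. The positive theorem of
\cite{BK} is used only in Corollary~\ref{plane}. We do not treat the
converse of Theorem~\ref{main} for $d\geq3$.

\section{Truncated series and the choice of scales}

Let $\nu(t)$ be the number of $n\geq1$ with $\mu_nt\leq1$. The sequence
$M_nt^n$ is non-increasing for $0\leq n\leq\nu(t)$ and takes the value
$h(t)$ at $n=\nu(t)$. As $t\to0$, we have $\nu(t)\to\infty$ and
$h(t)=O(t^N)$ for every $N$. Moreover,
\begin{equation}\label{hh}
   h(t/D)\leq t\,h(t),\qquad h(t/2)\leq h(t)^{1+t}\qquad(0<t\leq1).
\end{equation}
The first inequality follows from $M_{n+1}\leq D^{n+1}M_n$. For the
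second, note that $h(t/2)\leq2^{-\nu(t)}h(t)$ and
$h(t)^t\geq(t^t)^{\nu(t)}\geq2^{-\nu(t)}$.

For $F=\sum F_nz^n\in\C[[z]]$ and $R\geq1$ put
$$ |F|_R:=\sum_{n\geq0}\frac{|F_n|}{R^nM_n},\qquad
   F^{[t]}(z):=\sum_{n\leq\nu(t)}F_nz^n. $$
Since $M_mM_n\leq M_{m+n}$, we have $|FG|_R\leq|F|_R|G|_R$.

\begin{lemma}\label{trunc}
If $|F|_R,|G|_R<\infty$ and $|z|\leq t/R$, then
$$ |F^{[t]}(z)|\leq|F|_R,\qquad
   \big|(FG)^{[t]}(z)-F^{[t]}(z)G^{[t]}(z)\big|\leq|F|_R|G|_R\,h(t). $$
\end{lemma}

\begin{proof}
Put $a_n:=M_nt^n$ and $\nu:=\nu(t)$. The first inequality holds because
$a_n\leq1$ for $n\leq\nu$. The difference in the second consists of the
terms $F_mG_nz^{m+n}$ with $m,n\leq\nu<m+n$. For these indices,
log-convexity gives $a_ma_n\leq a_\nu a_{m+n-\nu}\leq h(t)$.
\end{proof}

\begin{lemma}\label{scales}
Let $j\geq2$ be an integer.

{\rm(i)} If $(G_\beta)$ fails and $\beta<\theta<1$, then there are
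arbitrarily small $\eps>0$ such that
$$ w(\eps/j)\geq j\,w(\eps)\quad\text{and}\quad
   w(\eps/j^3)\leq\exp(\eps^{-\theta})\,w(\eps). $$

{\rm(ii)} If $(G_0)$ fails, then there are arbitrarily small $\eps>0$
such that $w(\eps/j^3)\leq\frac32w(\eps)$.
\end{lemma}

\begin{proof}
Part (ii) is the failure of $(G_0)$ for $R=j^3$ and $c=\log\frac32$.

For (i), let $S:=\{s>0:\ w(s/j)\geq jw(s)\}$, a closed subset of
$(0,\infty)$. It accumulates at $0$. Otherwise $w(s)\leq C/s$ for small
$s$, and taking $s=C/n$ in $M_n\geq s^{-n}h(s)$ would give
$\mu_n\geq M_n^{1/n}\geq n/(eC)$ for large $n$. This is incompatible
with $\sum1/(n\mu_n)=\infty$.

There are arbitrarily small $t$ with $w(t/j^3)<\exp(t^{-\beta})w(t)$.
Given such a $t$, let $\eps$ be the least element of $S\cap[t,\infty)$.
Then $\eps\to0$ as $t\to0$, and the first inequality of (i) holds. If
$\eps=t$, so does the second.

Suppose $\eps>t$. By minimality and continuity, $w(s/j)\leq jw(s)$ for
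all $s\in[t,\eps]$. If $\eps\geq j^2t$, three applications give
$w(\eps/j^3)\leq j^3w(\eps)$. If $\eps<j^2t$, at most two applications
give $w(t)\leq j^2w(\eps)$, whence
$$ w(\eps/j^3)\leq w(t/j^3)\leq j^2\exp(j^2\eps^{-\beta})\,w(\eps). $$
In both cases the second inequality holds once $\eps$ is small.
\end{proof}

We end the section with weights to which our counterexamples apply.
They are staircase weights of the kind used in \cite{BK}.

\begin{example}\label{ex}
Put $\mu_n:=2^{e_k}$ for $2^k\leq n<2^{k+1}$, where the integers
$0=e_0\leq e_1\leq\dots$ are defined in stages $L=1,2,\dots$. Stage $L$
starts at the value $m=L(L-1)/2$. We keep this value for at least $2^m$
steps, up to an index $k\geq m+L$, and then raise it to $m+L$ in one of
the two ways below. Either way, $\mu_n\leq n$ and
$\sum1/(n\mu_n)\geq\frac12\sum2^{-e_k}=\infty$, so our standing
assumptions hold.

(a) Let $e_{k+i}:=m+i$ for $1\leq i\leq L$. Then
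$\mu_{2n-1}\leq\mu_{2n}\leq2\mu_n$, so $w(t/2)\geq2w(t)$ and $M$ has
moderate growth. For $t=2^{-m-1}$, however,
$$ w(t)\geq2^k\log2,\qquad w(t/2^{L-1})\leq2^{k+L}(m+L)\log2 . $$
Thus $w(t/2^{L-1})/w(t)\leq1/t$ for large $L$, and $(G_\beta)$ fails for
every $\beta>0$.

(b) Let $e_{k+1}:=m+L$. For fixed $\ell$ and $t=2^{-m-L+\ell}$, termwise
comparison gives $w(t/2^\ell)/w(t)\leq L/(L-\ell)$ when $L>\ell$. Hence
$(G_0)$ fails.
\end{example}

\section{Integral quotients in classes of moderate growth}

This section is devoted to the following positive result.

\begin{theorem}\label{normal}
If $M$ has moderate growth, then $A_d$ is integrally closed in its field
of fractions for every $d\geq1$.
\end{theorem}

\begin{remark}
The closest earlier results are the ultradifferentiable versions of
Joris's theorem: under moderate growth, a function is of class $\CM$ if
two coprime powers of it are. Thilliez~\cite{T3} proved this in one
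variable by holomorphic approximation, following an argument posted by
``fedja'' on MathOverflow. Nenning, Rainer and Schindl~\cite{NRS}
obtained it in all dimensions from uniform one-dimensional estimates. We
use both ideas for arbitrary integral equations. What makes this
possible is that the denominator has finite order.
\end{remark}

The proof reduces to a uniform estimate for formal series in one
variable.

\begin{lemma}\label{formal}
Assume that $M$ has moderate growth. For integers $m,\ell\geq1$ and
numbers $R,K\geq1$, there are $C,B>0$ with the following property.
Suppose that $F,\Psi,P_1,\dots,P_\ell\in\C[[z]]$ all have norm
$|\cdot|_R\leq K$, that $|\Psi_m|\geq1/K$, and that
$$ F^\ell+P_1F^{\ell-1}\Psi+\dots+P_\ell\Psi^\ell=0. $$
Then $F=\Psi G$, where $G\in\C[[z]]$ and $|G_n|\leq CB^nM_n$ for all $n$.
\end{lemma}

\begin{proof}
All constants, and the threshold $r_0$ below which $r>0$ is called
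small, depend only on $M,m,\ell,R,K$. Put $f_r:=F^{[Rr]}$ and
$\psi_r:=\Psi^{[Rr]}$. By Lemma~\ref{trunc}, on the disc $|z|\leq r$ the
truncations of all our series are bounded by $K$ and satisfy the given
equation up to an error $Ch(Rr)$. Where $|f_r|\geq2\ell K|\psi_r|$, the
first term of that equation is at least twice as large in modulus as the
sum of the others. Hence
\begin{equation}\label{dom}
   |f_r|\leq C|\psi_r|+Ch(Rr)^{1/\ell}\qquad(|z|\leq r).
\end{equation}

Let $T$ be the Taylor polynomial of $\Psi$ of degree $m$. For small $r$
and $|z|\leq r$ we have $|\psi_r-T|\leq KM_{m+1}(Rr)^{m+1}$. Choose
$s_r\in[r/2,r]$ at distance at least $r/(4m+4)$ from the moduli of the
roots of $T$. Since $|\Psi_m|\geq1/K$, for small $r$ we get
\begin{equation}\label{annulus}
   |\psi_r|\geq\tfrac12|T|\geq cr^m\quad\text{for}\quad
   s_r-\frac r{8m+8}\leq|z|\leq s_r,
\end{equation}
and Rouch\'e's theorem shows that $\psi_r$ has at most $m$ zeros in the
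disc $\Delta_r:=\{|z|\leq s_r\}$. Let $W$ be the monic polynomial with
these zeros, counted with multiplicity. As $|W|\leq1$ on $\Delta_r$, the
minimum principle for $\psi_r/W$ gives $|\psi_r|\geq cr^m|W|$ on
$\Delta_r$.

Put $\eta_r:=r^{-1}h(Rr)^{1/(\ell m)}$, which is $O(r^N)$ for every $N$.
Let $V$ be the union of the open discs of radius $\eta_r$ about the
zeros of $W$. It lies in $\Delta_r$, at distance at least $cr$ from
$\partial\Delta_r$. On $\Delta_r\setminus V$ we have
$|\psi_r|\geq cr^m\eta_r^m=c\,h(Rr)^{1/\ell}$, and therefore
$|f_r/\psi_r|\leq C$ by \eqref{dom}.

Write $f_r/\psi_r=g_r+q_r$, where $g_r$ is holomorphic near $\Delta_r$
and $q_r$ is the sum of the principal parts at the poles in $\Delta_r$.
For $z\in\partial\Delta_r$,
$$ |q_r(z)|=\left|\frac1{2\pi i}\int_{\partial V}
   \frac{f_r(\zeta)}{\psi_r(\zeta)}\,\frac{d\zeta}{z-\zeta}\right|
   \leq C\eta_r/r . $$
The maximum principle now yields
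\begin{equation}\label{approx}
   |g_r|\leq C,\qquad|f_r-\psi_rg_r|\leq C\eta_r/r\qquad\text{on }\Delta_r.
\end{equation}

We compare the scales $r$ and $r/2$. For $\nu(Rr)<n\leq\nu(Rr/2)$ we
have $M_n(Rr/2)^n\leq h(Rr)$. Thus $f_r-f_{r/2}$ and $\psi_r-\psi_{r/2}$
are bounded by $Kh(Rr)$ for $|z|\leq r/2$. Together with \eqref{approx},
this gives $|\psi_{r/2}(g_r-g_{r/2})|\leq C\eta_r/r$ on
$\Delta_{r/2}\subset\Delta_r$. Using \eqref{annulus} on
$\partial\Delta_{r/2}$ and the maximum principle, we obtain
$$ |g_r-g_{r/2}|\leq Cr^{-m-2}h(Rr)^{1/(\ell m)}\leq Cr\,h(B_1r)
   \qquad(|z|\leq r/4). $$
In the last step we iterated $(G_0)$ to get
$h(Rr)^{1/(\ell m)}\leq h(R'r)$ for some $R'$, and then applied the
first inequality of \eqref{hh} $m+3$ times.

By Cauchy's inequalities, the $n$-th Taylor coefficient of $g_r-g_{r/2}$
has modulus at most $Cr(4B_1)^nM_n$. Summing over $r=2^{-i}r_0$, we see
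that these functions $g_r$ converge coefficientwise to a series $G$ with
$|G_n|\leq CB^nM_n$. By \eqref{approx}, every coefficient of
$f_r-\psi_rg_r$ tends to $0$. Hence $F=\Psi G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Let $g=f/\psi$ be integral over $A_d$, so that
$f^\ell+p_1f^{\ell-1}\psi+\dots+p_\ell\psi^\ell=0$ with all germs in
$A_d$. We may assume that $\psi$ has order $m\geq1$ at $0$. Choose a
closed $d$-dimensional cube $\Sigma\subset\R^d$ on which the initial
form of $\psi$ has no zeros. There are a ball $\Omega$ about $0$ and
constants $R,K$ such that, for all $x\in\Omega$ and $v\in\Sigma$, the
Taylor series in $z$ of $f(x+zv)$, $\psi(x+zv)$ and $p_i(x+zv)$ satisfy
the hypotheses of Lemma~\ref{formal}.

On each segment in $\Omega$ with direction $v\in\Sigma$, the zeros of
$\psi$ have finite order. In particular, $\{\psi=0\}$ has measure zero.
By the lemma, $g$ extends smoothly along each such segment, with $n$-th
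derivative bounded by $CB^nn!M_n$. So $g\in L^\infty(\Omega)$.
Integrating by parts along the segments gives, for every test function
$\chi$ on $\Omega$,
$$ \Big|\sum_{|\alpha|=n}\frac{n!}{\alpha!}\,v^\alpha
   \langle\partial^\alpha g,\chi\rangle\Big|
   \leq CB^nn!M_n\|\chi\|_{L^1}\qquad(v\in\Sigma). $$
A polynomial of degree at most $n$ which is bounded by $1$ on $\Sigma$
has coefficients bounded by $C_\Sigma^n$. This follows from Bernstein's
growth inequality in each variable and Cauchy's inequalities.
Consequently, the distributional derivatives of $g$ satisfy
$$ \|\partial^\alpha g\|_{L^\infty(\Omega)}\leq
   C(C_\Sigma B)^{|\alpha|}\alpha!\,M_{|\alpha|}. $$
Thus $g$ agrees almost everywhere with a function of class $\CM$, and
$f\in\psi A_d$.
\end{proof}

\section{Functions vanishing on a real cusp}

Fix $0<\theta<1$ and an odd integer $p\geq3$ with $1-2/p>\theta$, and put
$$ \varphi(x,y):=y^2+x^p. $$
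Let $\B$ be the Banach algebra of real smooth functions on $Q=[-1,1]^2$
for which
$$ \|F\|:=\sum_{\alpha}\frac{\sup_Q|\partial^\alpha F|}
   {2^{|\alpha|}\alpha!\,M_{|\alpha|}}<\infty. $$
It contains all functions analytic near $Q$, and its elements define
germs in $A_2$. For $0<t\leq1$, let $T_t\subset\C^2$ be given by
$|\re x|,|\re y|<2$ and $|\im x|,|\im y|<t$. If $F$ extends
holomorphically to $T_t$, Cauchy's inequalities give
\begin{equation}\label{cauchy}
   \|F\|\leq\frac4{h(t)}\sup_{T_t}|F|.
\end{equation}

With an integer $j\geq5^p$ and a number $0<\eps<1$ we associate
\begin{equation}\label{param}
   \rho:=\eps/j,\qquad b:=\eps/j^2,\qquad\delta:=\eps/j^3,\qquad a:=b^{2/p}.
\end{equation}
We call $\eps$ \emph{$j$-admissible} if
$w(\delta)\leq\exp(\eps^{-\theta})w(\eps)$. The point $(a,ib)$ is a
non-real zero of $\varphi$. As a substitute for evaluation at this point
we use
$$ E(F):=\sum_{n\leq\nu(\rho)}\partial_y^nF(a,0)\,\frac{(ib)^n}{n!}. $$
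For small $\eps$ we have $E(\varphi)=0$. Lemma~\ref{trunc} with $R=2$
gives
\begin{equation}\label{E}
   |E(F)|\leq\|F\|,\qquad|E(FG)-E(F)E(G)|\leq\|F\|\,\|G\|\,h(\rho).
\end{equation}
When $\eps=\eps_j$, we write $\rho_j,b_j,\delta_j,a_j,E_j$.

\begin{theorem}\label{cusp}
For each $j\geq5^p$, let $S_j$ be a set of $j$-admissible numbers which
accumulates at $0$. Then there are $\eps_j\in S_j$ and $f_j\in\B$ with
$$ \eps_j\leq2^{-j},\qquad E_j(\varphi)=0,\qquad
   \tfrac12h(\eps_j)^{\eps_j}\leq|E_j(f_j)|\leq2, $$
such that, for every real sequence $c=(c_j)$ with
$|c_j|\leq\eps_jh(\eps_j)$, the series $u_c:=\sum_jc_jf_j$ converges in
$\B$ and has the following properties.
\begin{enumerate}
\item $E_j(u_c)=c_jE_j(f_j)+O\big(h(\rho_j)/\eps_j\big)$.
\item $|E_j(u_c)|\geq h(\rho_j)/(3\eps_j^2)$ for all large $j$ such that
$c_j=\eps_jh(\eps_j)$.
\item If $c'$ is another such sequence and $c_jc'_j=0$ for all $j$, then
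$u_cu_{c'}\in\varphi^2\B$.
\item If $w(\delta_j)\leq\frac32w(\eps_j)$ for all $j$, then
$u_c=\varphi g$ for a function $g:Q\to\R$ with $g^2,g^3\in\B$.
\end{enumerate}
\end{theorem}

\begin{remark}
That non-real branches close to $\R^2$ obstruct division was shown by
Thilliez~\cite{T1} for non-quasianalytic classes, and in \cite{BK} for
quasianalytic ones. As in \cite{BK}, we sum blocks which are
individually divisible by $\varphi$. Our blocks are different. They
exploit the loss of regularity in passing from $G(x^p)$ to $G$, which was
quantified by Nowak \cite[Section~2]{N}.
\end{remark}

We begin with a single block.

\begin{lemma}\label{block}
Fix $j\geq5^p$. For every sufficiently small $j$-admissible $\eps$, there
is a real analytic function $k$ on $\R^2$ such that
$$ \|\varphi^2k\|\leq\frac9{h(\eps)},\qquad
   \tfrac12h(\eps)^\eps\leq|E(\varphi^2k)|\leq2, $$
$$ \|(\varphi k)^n\|\leq\frac4{h(\delta)}\Big(\frac3{\delta^2}\Big)^n
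   \qquad(n\geq1). $$
\end{lemma}

\begin{proof}
Constants may depend on $p$ and $j$, but not on $\eps$. Note that
$a/\eps=j^{-4/p}\eps^{-(1-2/p)}$ tends to infinity faster than
$\eps^{-\theta}$. Consider the entire function
$$ \gamma(x):=\exp\big(-6w(\delta)\,e^{(a/2-x)/\eps}\big). $$
Since $\cos1>\frac12$, in the strip $|\im x|\leq\eps$ we have
$|\gamma|\leq1$, and $|\gamma|\leq h(\delta)^3$ where $\re x\leq a/2$. By
admissibility, $6w(\delta)e^{-a/(2\eps)}\leq\eps w(\eps)$ for small
$\eps$. Therefore
\begin{equation}\label{gamma}
   h(\eps)^\eps\leq\gamma(a)\leq1 .
\end{equation}

We now correct $\gamma$ so that it becomes an analytic function of $x^p$.
Let $\chi$ be a smooth function of $\re x$ with values in $[0,1]$, equal
to $0$ for $\re x\leq a/3$ and to $1$ for $\re x\geq a/2$, with
$|\bar\partial\chi|\leq C/a$. Put
$\Pi:=\{a/3\leq\re\xi\leq a/2,\ |\im\xi|\leq\eps\}$ and
$$ U(s):=\frac1\pi\iint_\Pi\gamma(\xi)\,\bar\partial\chi(\xi)\,
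   \frac{p\,\xi^{p-1}}{s-\xi^p}\,dA(\xi). $$
For small $\eps$ we have $\re\xi^p\geq(0.3a)^p$ on $\Pi$. Hence $U$ is
holomorphic in the half-plane $H:=\{\re s<(0.27a)^p\}$ and, since
$a^p=b^2$,
\begin{equation}\label{U}
   |U|\leq Ch(\delta)^3,\qquad|U'|\leq Ch(\delta)^3/b^2\qquad\text{on }H.
\end{equation}
The identity
$$ \frac{p\,\xi^{p-1}}{x^p-\xi^p}=\sum_{\omega^p=1}\frac1{\omega x-\xi} $$
expresses $U(x^p)$ as a sum of $p$ Cauchy transforms. Since
$\iint_\Pi|z-\xi|^{-1}dA(\xi)\leq Ca$ for all $z$, we get
$|U(x^p)|\leq Ch(\delta)^3$ for all $x\in\C$.

As $p$ is odd, each $\omega\neq1$ is non-real. For small $\eps$, the
rectangle $\omega^{-1}\Pi$ therefore misses the strip $|\im x|<\eps$. In
that strip only the term $\omega=1$ contributes to
$\bar\partial\,[U(x^p)]$, and its contribution is
$\gamma\,\bar\partial\chi$. Thus
$$ \Gamma(x):=\chi(x)\gamma(x)-U(x^p) $$
is holomorphic and bounded by $2$ for $|\im x|<\eps$. By symmetry it is
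real on $\R$.

Define $G:\R\to\R$ by $G(x^p)=\Gamma(x)$. This function is analytic away
from $0$, and $G(s)=-U(s)$ for $s<(a/3)^p$. So $G$ is analytic on $\R$.
By Taylor's formula,
$$ f(x,y):=G(x^p)-G(-y^2)-G'(-y^2)\,\varphi(x,y)=\varphi^2k, $$
where $k:=\int_0^1(1-\tau)\,G''(-y^2+\tau\varphi)\,d\tau$ is analytic on
$\R^2$. Equivalently,
$$ f=\Gamma(x)+V(x,y),\qquad V:=U(-y^2)+U'(-y^2)\,\varphi . $$

On $T_\delta$ we have $\re(-y^2)\leq\delta^2=a^p/j^2\leq(a/25)^p$, so
$-y^2\in H$. By \eqref{U}, $V$ is holomorphic on $T_\delta$ and, for small
$\eps$, bounded by $h(\delta)^2$. Now \eqref{cauchy} gives
$\|V\|\leq4h(\delta)$ and $\|\Gamma\|\leq8/h(\eps)$, which proves the
first estimate. Next,
$$ E(f)=\Gamma(a)+E(V)=\gamma(a)+O(h(\delta)). $$
Since $h(\delta)\leq h(\eps)=o(h(\eps)^\eps)$, the second estimate follows
from \eqref{gamma}.

By \eqref{cauchy}, the last estimate follows if $f/\varphi$ is holomorphic
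on $T_\delta$ and bounded there by $3/\delta^2$. We check this on two open
sets covering $T_\delta$, for small $\eps$.

If $\re x>a/5$, then $\re\varphi\geq(a/6)^p-\delta^2\geq\delta^2$, while
$|f|\leq3$.

If $\re x<a/4$, then $x^p\in H$. Indeed, either $|\re x|\leq a/4$ and
$|x|<0.27a$, or $\re x<-a/4$ and $\re x^p<0$. On this set
$\Gamma(x)=-U(x^p)$, so
$$ f/\varphi=U'(-y^2)-\int_0^1U'(-y^2+\tau\varphi)\,d\tau . $$
As $H$ is convex, this is holomorphic, and it is bounded by $1$ in view of
\eqref{U}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusp}]
All indices start at $5^p$. We choose $\eps_j$ and $k_j$ by induction. Put
$P_j:=1+\sum_{i<j}\|k_i\|$, and take $\eps_j\in S_j$ so small that
Lemma~\ref{block} applies, $E_j(\varphi)=0$, and
\begin{equation}\label{choice}
   \eps_j\leq2^{-j}P_j^{-2},\qquad
   \eps_j\leq2^{-j}h(\rho_i)\ \ (i<j),\qquad
   h(\eps_j)^{1/2}\leq\delta_j^6 .
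\end{equation}
Let $k_j$ be given by the lemma, and put $f_j:=\varphi^2k_j$. Then
$\|c_jf_j\|\leq9\eps_j$, so $u_c\in\B$. The functions
$K_j:=\sum_{i<j}c_ik_i$ satisfy $\|K_j\|\leq P_j$.

(1) Write $u_c=\varphi\cdot\varphi K_j+c_jf_j+\sum_{i>j}c_if_i$. By
\eqref{E} and $E_j(\varphi)=0$, the first term contributes at most
$\|\varphi\|^2P_jh(\rho_j)$ to $|E_j(u_c)|$, and $P_j\leq1/\eps_j$. By
\eqref{choice}, the last term contributes at most $9h(\rho_j)$.

(2) For $j\geq2D^3$, the inequalities \eqref{hh} give
$$ h(\rho_j)\leq\eps_j^3\,h(\eps_j/2)\leq\eps_j^3\,h(\eps_j)^{1+\eps_j}. $$
Hence $|c_jE_j(f_j)|\geq h(\rho_j)/(2\eps_j^2)$ when
$c_j=\eps_jh(\eps_j)$, and (1) applies.

(3) Let $K'_j$ correspond to $c'$. The product $u_cu_{c'}$ has no diagonal
terms. Grouping its terms by the larger index, we get
$$ u_cu_{c'}=\varphi^2\sum_j\big(K_j\,c'_jf_j+K'_j\,c_jf_j\big). $$
The $j$-th summand has norm at most $18P_j\eps_j$, so the series converges
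in $\B$.

(4) Put $g_j:=c_j\varphi k_j$ and $s_j:=\varphi K_j=\sum_{i<j}g_i$. By
assumption, $h(\delta_j)\geq h(\eps_j)^{3/2}$. Lemma~\ref{block} and
\eqref{choice} thus give
$$ \|g_j^2\|,\ \|g_j^3\|\leq108\,\eps_j\,h(\eps_j)^{1/2}\delta_j^{-6}
   \leq108\,\eps_j. $$
Moreover, $\|s_j\|\leq\|\varphi\|P_j$, and $s_jg_j=K_j\,c_jf_j$ has norm at
most $9P_j\eps_j$. Therefore both differences
$$ s_{j+1}^2-s_j^2=2s_jg_j+g_j^2,\qquad
   s_{j+1}^3-s_j^3=3s_j(s_jg_j)+3s_jg_j^2+g_j^3 $$
have norm $O(P_j^2\eps_j)=O(2^{-j})$. So $s_j^2$ and $s_j^3$ converge in
$\B$. Taking real cube roots, we see that $s_j$ converges pointwise to a
function $g$ with $g^2,g^3\in\B$. Since $\varphi s_j\to u_c$, we have
$\varphi g=u_c$.
\end{proof}

\section{Construction of the counterexamples}

We first transfer the functionals $E_j$ of Theorem~\ref{cusp} to germs. Let
$F,G\in A_2$. Since $a_j\to0$, the numbers $E_j(F)$ are defined for large
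$j$, and are eventually independent of the representative. For a suitable
$R$, the Taylor series at $y=0$ of $F(a_j,y)$ and $G(a_j,y)$ have bounded
norms $|\cdot|_R$, and $b_j\leq\rho_j/R$ once $j\geq R$. So
Lemma~\ref{trunc} gives
\begin{equation}\label{germ}
   E_j(F)=O(1),\qquad E_j(FG)=E_j(F)E_j(G)+O(h(\rho_j)).
\end{equation}
In particular,
\begin{equation}\label{test}
   F\in\varphi A_2\ \Longrightarrow\ E_j(F)=O(h(\rho_j)).
\end{equation}
Since $M_n(Rb_j)^n$ is non-increasing for $n\leq\nu(\rho_j)$, we also have
\begin{equation}\label{jet}
   E_j(F)=F(a_j,0)+ib_j\,\partial_yF(a_j,0)+O(b_j^2).
\end{equation}

The next theorem applies, in particular, to both weights of
Example~\ref{ex}.

\begin{theorem}\label{main}
Suppose that $(G_\beta)$ fails for some $0\leq\beta<1$, and let $d\geq2$.
Let $p>2/(1-\beta)$ be an odd integer and $\varphi=x_2^2+x_1^p$. Then there
are $u,v\in A_d$ such that:
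\begin{enumerate}
\item[(a)] $\varphi$ is irreducible and divides $uv$, but divides neither
$u$ nor $v$. Hence $A_d$ is not factorial.
\item[(b)] The module of relations between $u$ and $\varphi$ is not
finitely generated. Hence neither $A_d$ nor the sheaf $\CM$ on $\R^d$ is
coherent.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(c)] There are prime ideals $\mathfrak p_\sigma\subset A_d$,
$0<\sigma<1$, with $\mathfrak p_\tau\subsetneq\mathfrak p_\sigma$ whenever
$\sigma<\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to treat $d=2$. Indeed, restriction to the first coordinate
plane is a local homomorphism $A_d\to A_2$ which is the identity on
$A_2\subset A_d$. It preserves divisibility relations and proper
factorizations. It maps generators of the relations between $u$ and
$\varphi$ over $A_d$ to generators over $A_2$. Finally, chains of primes
pull back along it.

Choose $\theta$ with $\beta<\theta<1-2/p$. Apply Theorem~\ref{cusp} to the
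sets $S_j$ of those $\eps\in(0,1)$ which satisfy both inequalities of
Lemma~\ref{scales}(i), and put
$$ u:=\sum_{j\ \mathrm{odd}}\eps_jh(\eps_j)f_j,\qquad
   v:=\sum_{j\ \mathrm{even}}\eps_jh(\eps_j)f_j . $$

(a) Since $p$ is odd, $\varphi$ is irreducible in $\R[[x,y]]$, and hence in
$A_2$. It divides $uv$ by Theorem~\ref{cusp}(3). It divides neither factor,
by Theorem~\ref{cusp}(2) and \eqref{test}.

(b) The module of relations projects onto the ideal
$$ J:=\{F\in A_2:\ Fu\in\varphi A_2\}. $$
We claim that $J=\varphi A_2+xJ$. Let $F\in J$. By \eqref{germ} and
\eqref{test}, $E_j(F)E_j(u)=O(h(\rho_j))$. So Theorem~\ref{cusp}(2) gives
$E_j(F)=O(\eps_j^2)$ for odd $j$, and this is $o(b_j)$ because
$\eps_j\leq2^{-j}$. Taking real and imaginary parts in \eqref{jet}, we find
$$ F(0,0)=\partial_yF(0,0)=0 . $$
Division by coordinates gives $F(0,y)=y^2q(y)$ with $q\in A_1$, and then
$F=q\varphi+xF_1$ with $F_1\in A_2$. As $xF_1\in J$, we have
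$xF_1u=\varphi L$ for some $L\in A_2$. Setting $x=0$ shows that $x$ divides
$L$. Hence $F_1\in J$, which proves the claim.

If $J$ were finitely generated, Nakayama's lemma applied to $J/\varphi A_2$
would give $J=\varphi A_2$. But $v\in J\setminus\varphi A_2$ by (a).

(c) We compare rates of decay along an ultrafilter, as Henriksen~\cite{H}
did with multiplicities of zeros of entire functions. Fix a non-principal
ultrafilter $\mathcal U$ on the set of indices. For $0<\sigma<1$ and
$F\in A_2$ put
$$ \lambda_\sigma(F):=\lim_{\mathcal U}
   \frac{-\log|E_j(F)|}{j^\sigma w(\eps_j)}\in[0,\infty]. $$
We have $w(\rho_j)\geq jw(\eps_j)$ and $\log(1/\eps_j)=o(w(\eps_j))$.
Therefore an error $O(h(\rho_j)/\eps_j)$ in $E_j(F)$ does not affect this
limit. By linearity of $E_j$ and \eqref{germ},
$$ \lambda_\sigma(F+G)\geq\min\{\lambda_\sigma(F),\lambda_\sigma(G)\},\qquad
   \lambda_\sigma(FG)=\lambda_\sigma(F)+\lambda_\sigma(G), $$
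and $\lambda_\sigma(1)=0$. Thus
$\mathfrak p_\sigma:=\{F:\lambda_\sigma(F)=\infty\}$ is a prime ideal.
Clearly $\mathfrak p_\tau\subset\mathfrak p_\sigma$ for $\sigma<\tau$.

To see that the inclusion is strict, take
$c_j:=\min\{\eps_jh(\eps_j),\,h(\eps_j)^{j^\tau}\}$. For large $j$ the
minimum is the second number. Theorem~\ref{cusp}(1) and the bounds on
$E_j(f_j)$ give $\lambda_\tau(u_c)=1$ and $\lambda_\sigma(u_c)=\infty$.
\end{proof}

The same construction shows that the hypothesis of Theorem~\ref{normal} is
necessary.

\begin{theorem}\label{criterion}
For each $d\geq2$, the following are equivalent:
\begin{enumerate}
\item $M$ has moderate growth;
\item $A_d$ is integrally closed;
\item every real function germ $g$ with $g^2,g^3\in A_d$ belongs to $A_d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{normal} is the implication (1)$\Rightarrow$(2).

Assume (2), and let $g\neq0$ be as in (3). The fraction $g^3/g^2$ is a root
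of $X^3-g^3\in A_d[X]$, so it is an element of $A_d$. Its cube is $g^3$, so
it equals $g$. This proves (3).

Suppose that (1) fails. Take $\theta=\frac12$ and $p=5$, and let $S_j$
consist of the $\eps\in(0,1)$ which satisfy the inequality of
Lemma~\ref{scales}(ii). These numbers are $j$-admissible. With
$c_j=\eps_jh(\eps_j)$, Theorem~\ref{cusp}(4) gives $u_c=\varphi g$, where
$g^2,g^3\in A_2$. By Theorem~\ref{cusp}(2) and \eqref{test}, $g\notin A_2$.
Regarded as a function of $d$ variables, $g$ violates (3).
\end{proof}

In the plane, Theorem~\ref{main} is sharp. To see this we use the following
theorem of Belotto da Silva and Kiro \cite[Section~1.2]{BK}: \emph{if $M$
satisfies $(G_\beta)$ for every $0\leq\beta<1$, then $A_2$ is a regular
Noetherian local ring of dimension two.}

\begin{corollary}\label{plane}
The following are equivalent:
\begin{enumerate}
\item $M$ satisfies $(G_\beta)$ for every $0\leq\beta<1$;
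\item the sheaf $\CM$ on $\R^2$ is coherent;
\item the ring $A_2$ is coherent;
\item $A_2$ is factorial;
\item $A_2$ has finite Krull dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
Each of (2)--(5) implies (1) by Theorem~\ref{main}. Assume (1). Then $A_2$
is regular of dimension two, which gives (3)--(5).

To prove (2), it suffices by translation to consider sections
$F_1,\dots,F_q$ near $0$ whose germs generate a non-zero ideal $I$. Their
module of relations at $0$ is a second syzygy of $A_2/I$, hence free, of
rank $q-1$. Let the columns of a matrix $X$ form a basis of it. For each
non-maximal prime $\mathfrak p$, the ideal $I_{\mathfrak p}$ is free of rank
one. So the sequence
$$ 0\to A_2^{q-1}\xrightarrow{\,X\,}A_2^q\to I\to0 $$
splits at $\mathfrak p$, and some maximal minor of $X$ lies outside
$\mathfrak p$. The ideal of these minors therefore contains powers of $x$
and $y$. Hence $X$ has rank $q-1$ at every point $z\neq0$ near $0$.

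At such a point the cokernel of $X$ over the stalk $\CM_z$ is free of rank
one. The row $(F_1,\dots,F_q)$ induces a map from this cokernel to $\CM_z$.
This map is non-zero by quasianalyticity, and thus injective because $\CM_z$
is a domain. So the columns of $X$ generate the relations at $z$ as well.
\end{proof}

\begin{remark}
Decreasing sequences of germs of quasianalytic zero sets always stabilize
\cite[Theorem~6.1]{BM1}. Theorem~\ref{main}(c) shows that this does not
extend to the prime spectrum: prime ideals may satisfy neither chain
condition.
\end{remark}

\begin{remark}
For the weight of Example~\ref{ex}(a), the rings $A_d$, $d\geq2$, are
integrally closed but neither factorial nor coherent. For the weight of
Example~\ref{ex}(b), they are not integrally closed and Joris's theorem
fails. In one variable, by contrast, Joris's theorem holds for all the
classes considered here, since $A_1$ is a discrete valuation ring (cf.\
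\cite[Section~2]{T3}).
\end{remark}

\end{document}
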